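\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathcal F}
\newcommand{\cod}{\operatorname{cod}}
\newcommand{\eps}{\varepsilon}

\title[Umbilic points of arbitrary codimension]{Umbilic Points of Arbitrary Finite Codimension on Surfaces Immersed in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the patterns of lines of curvature at the umbilic points that appear in generic families of surfaces with any finite number of parameters. The same list describes all isolated umbilics of analytic surfaces. Elliptic sectors never occur. If the index is not one, a cyclic word is a complete topological invariant of the pair of principal foliations, and every word is realized. We bound the number of parameters needed for each word, and find all the patterns that need at most five.
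\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

The lines of maximal and minimal curvature of a surface in $\R^3$ form two orthogonal foliations, $\F_+$ and $\F_-$, which are singular at the umbilic points. Monge drew them on the ellipsoid. Darboux \cite{da} found the three patterns $D_1$, $D_2$, $D_3$ that they display at a generic umbilic, and Gutierrez and Sotomayor \cite{gs} identified these as the structurally stable ones.

Further patterns appear when the surface depends on parameters. Those of generic one-parameter families were obtained by Gutierrez, Sotomayor and Garcia \cite{ggs}, and those of generic two-parameter families by Garcia and Sotomayor \cite{cod2}. Their multiplicities were computed by Fernandes and Tari \cite{ft}. We know of no such list for three or more parameters.

Work on more degenerate umbilics has concentrated on the index. An isolated umbilic of an analytic surface has index at most one. This is the analytic case of the Loewner conjecture, the subject of long papers by Hamburger \cite{ha}, Bol \cite{bo}, Klotz \cite{kl} and Ivanov \cite{iv}. Gutierrez, Mercuri and S\'anchez-Bringas \cite{gms} reduced to it the case of smooth umbilics satisfying a {\L}ojasiewicz inequality. For arbitrary smooth surfaces the bound is false: counterexamples were announced in 2026 by Alp\"oge, who credits J.-P. Smith, and were simplified by Ando and Umehara \cite{au}. Umbilics given by homogeneous polynomials were studied by Ando \cite{an} and Guckenheimer \cite{gu}. By Bendixson's formula, the index bound says that the elliptic sectors of a principal foliation do not outnumber the hyperbolic ones. Obstructions to certain elliptic sectors were found by Lazarovici \cite{la} and Smyth \cite{sm}.

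This paper extends the main theorem of \cite{cod2} to any number of parameters. Call an umbilic \emph{of finite type} if the difference of the principal curvatures is bounded below by a power of the distance to it. Isolated umbilics of analytic surfaces are of finite type. So are all the umbilics of a generic family with finitely many parameters.

We show that at such a point there are \emph{no} elliptic sectors. When the index is not one, the lines of curvature that tend to the point come in $2h$ groups, which belong alternately to $\F_+$ and $\F_-$. A group is either a single line, written $+$ or $-$, or a parabolic sector, written $\oplus$ or $\ominus$. The resulting cyclic word determines the pair of foliations up to homeomorphism. When the index is one, one foliation is a node and the other turns around the point. We call this pattern $O$. The proof does not use the index bound, and so gives a new proof of it.

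Conversely, every word occurs stably in families. The least number of parameters needed, called the \emph{codimension} of the word, lies between $h(h+1)/2-6$ and $24h^2$. Table \ref{tab} lists all the patterns of codimension at most five. Its first three rows are those of the papers cited above.

\begin{table}[htbp]
\begin{tabular}{cl}
codimension & patterns\\ \hline
0 & $D_1=({+}{-})$,\quad $D_2=({\oplus}{\ominus})$,\quad $D_3=({+}{-}{+}{-}{+}{-})$\\
1 & $D^1_{2,3}=({\oplus}{-}{+}{-})$\\
2 & $D^2_{2h}=({+}{-}{+}{-})$\\
3 & $({\oplus}{-})$\\
4 & $O$,\quad $({\oplus}{-}{\oplus}{-})$,\quad $({+}{-}{+}{-}{+}{-}{+}{-})$\\
5 & $({\oplus}{-}{+}{-}{+}{-})$\\ \hline
\end{tabular}
\medskip
\caption{The patterns of codimension at most five, up to exchange of the two foliations. In codimension three one foliation is that of $D_1$ and the other is that of $D_2$.}\label{tab}
\end{table}

Section \ref{sec:2} sets up the differential equation and the models. The classification is proved in Section \ref{sec:3}. Section \ref{sec:4} shows how to read the word from a jet and constructs jets with a given word. The consequences for families are collected in Section \ref{sec:5}.

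\section{Preliminaries on Umbilic Points}\label{sec:2}

Throughout, \emph{smooth} means $C^\infty$. The facts used about semialgebraic sets can be found in \cite{bcr}, and those about planar vector fields in \cite{dla}.

\subsection{Reduction to a Hessian}\label{ssec:hess}

We use the classical parametrization of Ribaucour; see \cite{afu}. Let $\alpha(u,v)=(u,v,\varphi(u,v))$ be a Monge chart at an umbilic point, with $\varphi=\frac k2(u^2+v^2)+O(3)$, and let $\nu$ be the upward unit normal. Put $F=\varphi/(1+\nu_3)$ and take $(x,y)=(u,v)-F\,(\nu_1,\nu_2)$ as new coordinates. The relation $\nu\cdot d\alpha=0$ gives
\[
\alpha=(x,y,F)+F\nu,\qquad \nu=-e_3+\mu\,(-\nabla F,1),\qquad \mu=\frac{2}{1+|\nabla F|^2}.
\]
Conversely, these formulas define a surface for every $F=O(2)$. The map $R\xi=(\xi,0)+\mu(\xi\cdot\nabla F)(-\nabla F,1)$ is an isometry of $\R^2$ onto the tangent plane, and
\[
d\nu=-\mu R\circ D^2F,\qquad d\alpha=R\circ(I-\mu F\,D^2F).
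\]
So the principal directions are the eigendirections of $D^2F$, and the larger eigenvalue corresponds to $\F_+$. The same holds for
\[
f=F-\tfrac k4(x^2+y^2)=O(3).
\]
The terms of degree $j\ge3$ of $f$ are half those of $\varphi$, plus a polynomial in the lower order coefficients of $\varphi$. Hence, for fixed $k$, the jets of $f$ and of $\varphi$ correspond diffeomorphically.

From now on we work with $f$. A graph $y=y(x)$ is a line of curvature when $\Phi(x,y,y')=0$, where
\begin{equation}\label{eq:lc}
\Phi(x,y,p)=f_{xy}(1-p^2)-(f_{xx}-f_{yy})\,p .
\end{equation}
Let $\lambda_+\ge\lambda_-$ be the eigenvalues of $D^2f$, put $\rho=\lambda_+-\lambda_-$, and let $(r,\theta)$ be polar coordinates. The umbilic is of finite type exactly when, for some integer $N$,
\begin{equation}\label{eq:loj}
\rho\ge r^N\quad\text{near the origin.}
\end{equation}
For an isolated umbilic of an analytic surface, this is the inequality of {\L}ojasiewicz.

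Under \eqref{eq:loj}, $f=r^mg(\theta)+O(r^{m+1})$ with $g\not\equiv0$. We call $m\ge3$ the \emph{order} of the umbilic. In the polar frame $e_r,e_\theta$ put
\[
a=r^{2-m}\big(D^2f(e_r,e_r)-D^2f(e_\theta,e_\theta)\big),\qquad b=2r^{2-m}D^2f(e_r,e_\theta).
\]
These functions of $(r,\theta)$ are smooth up to $r=0$, and
\begin{equation}\label{eq:ab}
a(0,\theta)=m(m-2)g-g'',\qquad b(0,\theta)=2(m-1)g'.
\end{equation}
If $\psi$ is the angle from $e_r$ to $\F_+$, then $(a,b)$ is a positive multiple of $(\cos2\psi,\sin2\psi)$. Thus $\F_\pm$ is tangent to the circles only where $b=0$ and $\pm a<0$. Elsewhere it is given by the vector field
\begin{equation}\label{eq:X}
X_\pm=r\frac{\partial}{\partial r}+\frac{b}{a\pm\sqrt{a^2+b^2}}\,\frac{\partial}{\partial\theta}.
\end{equation}
Changing $f$ to $-f$ exchanges the two foliations.

\subsection{The Models}\label{ssec:models}

A \emph{corner} is the square $[0,1]^2$ with its two coordinate foliations and with singular point $(0,0)$. A \emph{fan} is the same square, with coordinates $(s,t)$, in which the side $s=0$ is collapsed to the singular point. The leaves $t=\mathrm{const}$ of a fan are called \emph{radial}.

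A \emph{word} is a cyclic sequence of $2h\ge2$ letters with alternating signs, each of which is \emph{thin} ($+$, $-$) or \emph{thick} ($\oplus$, $\ominus$). Words are taken up to rotation and reversal. We write $T$ for the number of thick letters.

The model of a word is built as follows. For the $i$-th letter take a radial segment if the letter is thin, and a fan if it is thick. Call its radial coordinate $s_i\in[0,1]$, and assign its radial leaves to the foliation with the sign of the letter. Between the $i$-th and the $(i+1)$-th pieces glue a corner with coordinates $(s_i,s_{i+1})$.

Each foliation of the model has $h$ hyperbolic sectors, one parabolic sector for each thick letter of its sign, and no elliptic sector. The index is $1-h/2$. Only the radial leaves tend to the singular point, so different words give inequivalent models. Here an \emph{equivalence} is a local homeomorphism that preserves each of the two foliations.

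The pattern $O$ consists of a single fan whose sides $t=0$ and $t=1$ are glued by a germ $\Pi$ of homeomorphism at $s=0$. Its index is one, and we assign to it $h=0$. Up to equivalence it is determined by the sign of the radial leaves and the conjugacy class of the return map $\Pi$.

\section{Patterns of Umbilic Points of Finite Type}\label{sec:3}

In this section $f$ is smooth and satisfies \eqref{eq:loj} for $0<r<r_0$. We lift the foliations to the universal covering $S=(0,r_0)\times\R$ of the punctured disc. There they are orientable, and Poincar\'e--Bendixson theory gives two facts.

\begin{itemize}
\item[(P1)] A leaf meets an arc transversal to its foliation at most once. In particular, two leaves of different foliations meet at most once.
\item[(P2)] If a half-leaf stays in a set $\{r\le r_1,\ |\theta|\le C\}$ with $r_1<r_0$, then $r\to0$ along it.
\end{itemize}

A half-leaf along which $r\to0$ and $\theta$ is bounded is called \emph{characteristic}. Its \emph{sign} is that of its foliation.

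\subsection{Characteristic Leaves}

A \emph{branch} is a germ of semialgebraic half-curve at the origin, or a lift of one to $S$. A function $G$ on the punctured disc is \emph{tame} if, for every $K$, it differs by $O(r^K)$ from a continuous semialgebraic function.

Smooth functions on the disc are tame. So are the entries of the orthogonal projection onto the direction of $\F_+$: by \eqref{eq:loj}, replacing $f$ by its Taylor polynomial of large degree $K$ changes them by $O(r^{K-1-N})$. Polynomials in these functions and in $1/r$ are tame as well.

\begin{lemma}\label{lem:tame}
Along a characteristic leaf every tame function has a limit in $[-\infty,\infty]$. The leaf has finite length and a limit tangent at the origin. In particular it is a graph $\theta=\theta(r)$ for small $r$, and its arc length from the origin is asymptotic to $r$.
\end{lemma}

\begin{proof}
We first show that every open semialgebraic sector contains a branch transversal to both foliations. Take any branch in the sector. After a rotation it is given by a Puiseux series $y=z(x)$, $x>0$, with $z'\to0$. Along such a curve $\Phi$ has an asymptotic expansion in fractional powers of $x$. If this expansion is not zero, the branch is transversal.

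Suppose that it is zero. Since $|\Phi|+|\Phi_p|\ge c\rho$ for small $p$, the order of $\Phi_p$ along the branch is at most $N$. Along $y=z(x)+x^K$ we have
\[
\Phi=x^{K-1}(x\Phi_y+K\Phi_p)+O(x^{2K-2}),
\]
with $\Phi_y,\Phi_p$ evaluated on the original branch. The bracket has order at most $N$ for all $K$ with at most one exception. So for large $K$ the new branch is transversal, and it lies in the sector.

Now suppose that a tame function has no limit along a characteristic leaf. Then there are a continuous semialgebraic function $G$ and numbers $c<c'$ such that the leaf passes infinitely often from $\{G=c\}$ to $\{G=c'\}$. The germ of $\{c<G<c'\}$ is a finite union of open sectors. Choose a transversal branch in each. Every passage near the origin crosses one of these branches. Only finitely many of their lifts are involved, because $\theta$ is bounded. This contradicts (P1).

It follows that the projection onto $\F_+$ has a limit along the leaf. Hence so does the unit tangent, and the remaining assertions follow.
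\end{proof}

\subsection{The Sign of $f$ on a Parabolic Sector}

\begin{lemma}\label{lem:sign}
Let $\Lambda\subset S$ be an arc transversal to $\F_+$. Suppose that the half-leaves of $\F_+$ leaving $\Lambda$ on one side are characteristic and lie in a region where $\theta$ is bounded. Then on one of them, near the origin,
\[
\lambda_+>0\quad\text{and}\quad f\ge c\,r^{N+3}\quad\text{for some }c>0 .
\]
For $\F_-$ the same holds with $\lambda_-<0$ and $f\le-c\,r^{N+3}$.
\end{lemma}

\begin{proof}
Let $v$ be the unit field that orients these half-leaves towards the origin. Write $D^2f=\lambda_-I+\rho\,v\otimes v$. The component along $v$ of the Codazzi identity $\operatorname{div}D^2f=\nabla\Delta f$ is
\[
\operatorname{div}(\rho v)=v(\lambda_+).
\]
Let $\phi_t$ be the flow of $v$, and let $\ell(\xi)$ be the length of the half-leaf from $\xi\in\Lambda$. Let $w(t,\xi)>0$ be the Jacobian of $(t,\xi)\mapsto\phi_t(\xi)$ with respect to Euclidean area. Since $\partial_t\log w=\operatorname{div}v$,
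\begin{equation}\label{eq:w}
\partial_t\log(\rho w)=v(\lambda_+)/\rho .
\end{equation}
The map $(t,\xi)\mapsto\phi_t(\xi)$ is injective by (P1), and its image has finite area. So we can fix $\xi$ with $\int_0^{\ell}w\,dt<\infty$.

We have $v(\lambda_+)=D^3f(v,v,v)$. The function $r^{-N}D^3f(v,v,v)\,(v\cdot e_r)$ is even in $v$ and tame, and $v\cdot e_r\to-1$ along the leaf. Hence $-v(\lambda_+)/r^N$ has a limit along the leaf.

Suppose that this limit is not $+\infty$. By \eqref{eq:loj}, the right side of \eqref{eq:w} is then bounded below, so $\rho w\ge c>0$. But $\rho\le Cr\le C(\ell-t)$, so $\int_0^\ell w\,dt=\infty$. This is a contradiction.

Let $s=\ell-t$ be the arc length from the origin. We have shown that $d\lambda_+/ds\ge s^N$ for small $s$, so $\lambda_+\ge c\,s^{N+1}$. Along the leaf $d(\nabla f)/ds=-\lambda_+v$, and therefore
\[
\frac{df}{ds}=\int_0^s\lambda_+(s')\,v(s')\cdot v(s)\,ds'\ \ge\ \frac12\int_0^s\lambda_+(s')\,ds'
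\]
for small $s$. One more integration gives the estimate for $f$. For $\F_-$, apply the result to $-f$.
\end{proof}

\subsection{Absence of Elliptic Sectors}

The next proposition is the main step. If it failed, Lemma \ref{lem:sign} would force $f$ to change sign between the two leaves. We show that a curve along which it changes sign is incompatible with the shape of the region between them.

\begin{proposition}\label{prop:bigon}
Two characteristic leaves of opposite signs never start at the same point of $S$. Consequently, no leaf has both of its halves characteristic.
\end{proposition}

\begin{proof}
The second assertion follows from the first. Indeed, an orthogonal half-leaf entering the loop would be characteristic, by (P1) and (P2).

Suppose that characteristic leaves $\gamma$ of $\F_+$ and $\delta$ of $\F_-$ start at $P$. They meet only at $P$. Together with a segment of $\{r=0\}$, possibly a point, they bound an open region. We call such a region a \emph{bigon} if its angle at $P$ is $\pi/2$. If the angle is $3\pi/2$, the other two half-leaves from $P$ are trapped in the region. They are then characteristic and cut it into three bigons. In either case there is a bigon $\Omega_0$. Let $\Theta$ exceed the oscillation of $\theta$ on $\Omega_0$.

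\emph{Step 1: a finite set of branches.} Let $\tilde f$ be the Taylor polynomial of $f$ of degree $N+5$, and put
\[
E_\pm=\{\,|\tilde f|\le\Theta r^{N+4},\ \ \pm\tilde f_\theta\ge r^{N+4},\ \ r>0\,\}.
\]
The germs of these semialgebraic sets have finitely many components. Choose a branch in each. Let $\mathcal Z$ be the finite set of those lifts of these branches that lie in $\Omega_0$.

Let $Z$ be a branch in $E_\pm$, with unit tangent $t$ pointing away from the origin. Let $J$ be the rotation by $\pi/2$. We claim that, near the origin,
\begin{equation}\label{eq:tors}
\pm D^2f(t,Jt)>0\quad\text{on }Z .
\end{equation}
Along $Z$, the vector $V=\nabla\tilde f$ is a Puiseux series in $r$ of some order $\beta>0$. Therefore
\[
D^2\tilde f\cdot t=\frac{dV}{ds}=\frac\beta r\,\big(V+o(|V|)\big).
\]
The Puiseux series $\tilde f|_Z$ is $O(r^{N+4})$, so $V\cdot t=O(r^{N+3})$. Also $\pm V\cdot e_\theta\ge r^{N+3}$ and $Jt=e_\theta+o(1)$. Hence $|V|\le C|V\cdot e_\theta|$, and
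\[
\pm D^2\tilde f(t,Jt)=\pm\frac\beta r\,(V\cdot e_\theta)(1+o(1))\ge c\,r^{N+2}.
\]
Since $D^2(f-\tilde f)=O(r^{N+4})$, this proves \eqref{eq:tors}. In particular $Z$ is transversal to both foliations.

\emph{Step 2: a minimal bigon.} Among the bigons contained in $\Omega_0$, choose one, $\Omega$, that contains the fewest germs of $\mathcal Z$. Call its sides $\gamma$ and $\delta$ again. Let $v_+$ and $v_-$ be the unit fields on $S$, tangent to $\F_+$ and $\F_-$, that orient $\gamma$ and $\delta$ towards the origin. The field $v_+$ points into $\Omega$ along $\delta$, and $v_-$ points into $\Omega$ along $\gamma$. So the forward half-leaves of both fields from points of $\overline\Omega$ stay in $\overline\Omega$ and are characteristic.

Apply Lemma \ref{lem:sign} to an arc of $\delta$, and replace $\gamma$ by the leaf obtained. Then apply it to an arc of the new $\gamma$, and replace $\delta$. The smaller bigon, still called $\Omega$, is still minimal. Near the origin,
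\[
f\ge c\,r^{N+3}\ \text{ on }\gamma,\qquad f\le-c\,r^{N+3}\ \text{ on }\delta .
\]
A reflection exchanges $E_+$ and $E_-$, so we may assume that $\theta$ is smaller on $\gamma$ than on $\delta$ for small $r$. The positively oriented boundary of $\Omega$ then runs outwards along $\gamma$, turns left, and returns along $\delta$. This means that $v_-=-Jv_+$.

On the arc of a small circle from $\gamma$ to $\delta$, the function $\tilde f$ passes from above $\Theta r^{N+4}$ to below $-\Theta r^{N+4}$. By the mean value theorem the arc meets $E_-$. Near the origin $\gamma$ and $\delta$ avoid $E_-$. So $\Omega$ contains the germ of a whole lifted component of $E_-$, and with it a branch $Z\in\mathcal Z$. On $Z$, by \eqref{eq:tors},
\begin{equation}\label{eq:opp}
0>D^2f(t,Jt)=\rho\,(t\cdot v_+)(Jt\cdot v_+)=\rho\,(t\cdot v_+)(t\cdot v_-).
\end{equation}

\emph{Step 3: removing $Z$.} Take a point $z\in Z$ near the origin. The forward half-leaves of $v_+$ and $v_-$ from $z$ bound a region $\Omega_z\subset\Omega$. By (P1), the open arc of $Z$ between $z$ and the origin meets no leaf through $z$.

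If the angle of $\Omega_z$ at $z$ is $\pi/2$, then by \eqref{eq:opp} this arc starts outside $\Omega_z$, and so it stays outside. If the angle is $3\pi/2$, then $\Omega_z$ splits into three bigons, and the arc lies in at most one of them. In both cases some bigon inside $\Omega$ does not contain the germ of $Z$. This contradicts the minimality of $\Omega$.
\end{proof}

\subsection{The Classification}

\begin{theorem}\label{th:1}
Near an umbilic point of finite type and order $m$, the pair of principal foliations either has the pattern $O$ or is equivalent to the model of exactly one word. This word has $h\le m$. In particular there are no elliptic sectors, and the index is $1-h/2$.
\end{theorem}

\begin{proof}
\emph{Step 1: runs of characteristic leaves.} There is at least one characteristic leaf. To see this, we may assume that $g$ has a positive maximum, at $\theta_0$. Then $a(0,\theta_0)>0$, and $X_+$ is smooth near $(0,\theta_0)$. This is a singular point of $X_+$, with eigenvalues $1$ and $(m-1)g''/a\le0$. Its unstable manifold gives the leaf.

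By Lemma \ref{lem:tame} and (P1), the germs of characteristic leaves are totally ordered by the value of $\theta(r)$ for small $r$. A \emph{run} is a maximal interval of germs of the same sign. A characteristic leaf is asymptotically radial, so $a$ has the sign of the leaf along it. By \eqref{eq:ab}, $a(0,\cdot)$ is a nonzero trigonometric polynomial of degree at most $m$. By Rolle's theorem, $a(r,\cdot)$ has at most $2m$ zeros per period for small $r$. So either all characteristic leaves have the same sign, or there are $2h$ runs per period, with $1\le h\le m$.

\emph{Step 2: the leaves that cross a characteristic leaf.} Let $\gamma$ be a characteristic leaf, say of $\F_+$, parametrized by $r\le r_1$. Let $\gamma'$ be its translate by $2\pi$, and let $D$ be the closed part of $\{r\le r_1\}$ between them. Let $C_s$ be the arc of $\F_-$ that enters $D$ at $\gamma(s)$. It cannot return to $\gamma$, and by Proposition \ref{prop:bigon} it is not characteristic. So it ends at a first point $\xi(s)$ of $\partial D\setminus\gamma$. The arcs are disjoint, so $\xi(s)$ moves monotonically along $\partial D$ as $s\to0$. There are two cases.

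\emph{Case A: $\xi(s)$ tends to the origin along $\gamma'$.} For a small $s_0$, let $R$ be the region bounded by $\gamma$, $C_{s_0}$ and $\gamma'$. By Proposition \ref{prop:bigon}, every leaf of $\F_-$ in $R$ meets $\gamma$ or $\gamma'$, so it is one of the arcs $C_s$. A leaf of $\F_+$ in $R$ reaches $C_{s_0}$ in the direction of increasing $s$. In the other direction it is trapped, and hence characteristic. So it crosses every $C_s$ exactly once. Thus $R$ is a fan, all characteristic leaves have the same sign, and the pattern is $O$.

\emph{Case B: $\xi(s)$ tends to a point $\xi_0\in S$.} The reversed arcs $C_s$ converge, on compact time intervals, to a half-leaf $\delta$ of $\F_-$ from $\xi_0$. Their endpoints $\gamma(s)$ tend to the origin, so all of $\delta$ is obtained in this way. Hence $\delta$ stays in $D$ and is characteristic.

Take a point $Q\in\delta$ near the origin, and a short arc $\Lambda$ of $\F_+$ from $Q$, on the side where the $C_s$ lie. For $s\le s_0$, the arc $C_s$ meets $\Lambda$ at a point that tends continuously and monotonically to $Q$. Let $R$ be the region bounded by $\gamma$, $C_{s_0}$, $\Lambda$ and $\delta$. By Proposition \ref{prop:bigon}, every leaf of $\F_-$ inside $R$ meets $\gamma$ or $\Lambda$. So the arcs $C_s$ and $C_0=\delta$ fill $R$.

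A leaf of $\F_+$ in $R$ reaches $C_{s_0}$ in the direction of increasing $s$. In the other direction it either reaches $\delta$ or is characteristic. In both cases it crosses every $C_s$ with $s>0$ exactly once. The leaves that reach $\delta$ form a relatively open interval of $C_{s_0}$ that ends at $\Lambda$, since a leaf between one of them and $\Lambda$ cannot be characteristic. The others form a closed interval, from $\gamma$ to a leaf $\gamma^*$, which may equal $\gamma$.

The part of $R$ between $\gamma$ and $\gamma^*$ is therefore a fan or a single leaf. Between $\gamma^*$ and $\delta$, let $u$ be the value of $r$ at which the leaf of $\F_+$ meets $\delta$, and put $u=0$ on $\gamma^*$. Then $(s,u)$ is a homeomorphism of this part onto a rectangle without its vertex $(0,0)$. So this part is a corner. The homeomorphisms onto fans and corners extend to the origin, which is the point at infinity of the one-point compactification of each piece.

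\emph{Step 3: gluing.} In Case B, the leaf $\gamma^*$ is the last one of its run and $\delta$ is the first one of the next run. So both signs occur, Case B holds for every characteristic leaf, and every run has a first leaf. Apply the construction to the first leaves of $2h$ consecutive runs. We get a cyclic chain of $2h$ fans or single leaves, separated by corners.

Let $s_i$ be the parameter on the first leaf of the $i$-th run. The corner that follows this run has coordinates $(s_i,s_{i+1})$. Restrict each $s_i$ to a small interval, and rescale the interval to $[0,1]$. The pieces then form a neighborhood of the umbilic, and their coordinates define an equivalence with the model of a word. Uniqueness was noted in Subsection \ref{ssec:models}.
\end{proof}

\section{Recognition and Realization of the Patterns}\label{sec:4}

\subsection{Reading the Word from the Leading Form}

Let $f$ be of finite type. If $g$ is constant, then $a$ has no zeros near $r=0$, and the pattern is $O$. Assume that $g$ is not constant.

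Along a characteristic leaf $b=o(a)$. So, by \eqref{eq:ab}, the limit direction of the leaf is a critical point $\theta_0$ of $g$. We attach a sign $\sigma$ to the critical points of two kinds.
\begin{itemize}
\item $\theta_0$ is \emph{regular} if $a(0,\theta_0)\ne0$. Then $\sigma$ is the sign of $a(0,\theta_0)$.
\item $\theta_0$ is \emph{neutral} if $a(0,\theta_0)=0$ and $g(\theta_0)\neq0$. Then $g''(\theta_0)\ne0$, so $\{b=0\}$ is a smooth curve through $(0,\theta_0)$, transversal to $r=0$. The umbilic is isolated, so $a$ has a constant sign on this curve for small $r>0$. This sign is $\sigma$.
\end{itemize}
Every other critical point is a zero of $g$ of multiplicity at least three. For homogeneous polynomials, the role of the critical directions was studied by Ando \cite{an}.

\begin{lemma}\label{lem:dir}
Let $\theta_0$ be regular or neutral, with sign $\sigma$. There are characteristic leaves with limit direction $\theta_0$, and they all have sign $\sigma$. If $\theta_0$ is a local maximum of $\sigma g$, there is only one. If it is not, then $\sigma g(\theta_0)>0$.
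\end{lemma}

\begin{proof}
The last assertion follows from $m(m-2)\sigma g=\sigma a+\sigma g''$.

Let $\theta_0$ be regular. The leaves have the sign of $a$, which is $\sigma$. The field $X_\sigma$ is smooth near $(0,\theta_0)$ and has a hyperbolic or semi-hyperbolic singular point there, with eigenvalue $1$ transversally to $r=0$. On $r=0$ the field has the sign of $\sigma g'$ and vanishes to finite order. So some orbit in $r>0$ tends to the point. At a local maximum of $\sigma g$ the point is a topological saddle, and this orbit is unique.

Let $\theta_0$ be neutral. On a characteristic leaf $b=o(a)$, and $b_\theta\ne0$. So the leaf is at angular distance $o(|a|)$ from the curve $\{b=0\}$. Hence $a$ has the same sign on the leaf as on that curve, and the leaf has sign $\sigma$.

In a thin sector around $\theta_0$, the leaves of $\F_\sigma$ are graphs $\theta(r)$, and $\theta'$ has the sign of $\sigma b$. Follow them with $r$ decreasing. At a minimum of $\sigma g$ they all stay in the sector. At a maximum, those that leave by one side and those that leave by the other form two disjoint nonempty open sets, so some leaf stays.

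Two such leaves would bound a fan, and Lemma \ref{lem:sign} would give $\sigma f>0$ on a leaf of this fan. But at a neutral maximum of $\sigma g$ we have $m(m-2)\sigma g=\sigma g''<0$. So the leaf is unique.
\end{proof}

\begin{proposition}\label{prop:read}
Suppose that $g$ is not constant and has no zero of multiplicity three or more. List the signs of its critical points in cyclic order. If they are all equal, the pattern is $O$. Otherwise the letters of the word are the maximal strings of equal signs, and a letter is thin exactly when its string has length one.

A thick string of sign $\sigma$ contains at least three zeros of $g'$, counted with multiplicity, and $\sigma g>0$ at all its points. In particular $h+T\le m$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:dir}, the strings correspond to the runs, and a string of length at least two is thick.

Suppose that $\theta_0$ has sign $\sigma$ and is not a local maximum of $\sigma g$. Then $\sigma g(\theta_0)>0$. Move from $\theta_0$ in a direction in which $\sigma g$ increases. At the next critical point $\sigma g>0$ and $\sigma g''\le0$, so that point also has sign $\sigma$. Hence a string of length one consists of a local maximum of $\sigma g$, and is thin.

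In a longer string, every local maximum of $\sigma g$ is adjacent to a point of the string that is not one. So $\sigma g>0$ on the whole string. A point that is not a local maximum is either a multiple zero of $g'$, or a local minimum, and then both its neighbors are in the string. This gives the three zeros. Finally, $g'$ has at most $2m$ zeros, so $(2h-T)+3T\le2m$.
\end{proof}

\begin{remark}\label{rem:sym}
We have $g(\theta+\pi)=(-1)^mg(\theta)$. If all the critical points are regular, the word is therefore invariant under the half turn, with the signs exchanged when $m$ is odd. In that case $h\equiv m\pmod 2$ and $T$ is even.
\end{remark}

\subsection{Umbilic Points with a Prescribed Word}

Let $\mathcal J^l$ be the space of $l$-jets at $0$ of functions $f=O(3)$. For $l\ge m$, the jets of order at least $m$ form a linear subspace of codimension
\[
c_m=\sum_{j=3}^{m-1}(j+1)=\frac{m(m+1)}2-6 .
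\]
A nonempty submanifold of $\mathcal J^l$ \emph{realizes} a pattern if every smooth $f$ with jet in it is of finite type and has that pattern.

Consider signs $\eps_j$, $j\in\mathbb Z/2m$, with $\eps_{j+m}=(-1)^m\eps_j$. Call $j$ \emph{outer} if $\eps_j=(-1)^j$, and \emph{inner} otherwise.

\begin{lemma}\label{lem:real}
Suppose that no two inner indices are adjacent. Let $\sigma_j$, $j\in\mathbb Z/2m$, be signs with $\sigma_j=\eps_j$ for all outer $j$. Put
\[
A=\{\,0\le j<m:\ \sigma_{j+m}\ne(-1)^m\sigma_j\,\},
\]
and suppose that $3|A|\le m$. Then the pattern that Proposition \ref{prop:read} assigns to the sequence $(\sigma_j)$ is realized by a submanifold of $\mathcal J^{m+1}$ of codimension $c_m+|A|$.
\end{lemma}

\begin{proof}
\emph{Step 1: prescribing critical values.} We need a trigonometric version of a theorem of Davis \cite{dav}. Consider the restrictions $g$ to the unit circle of the forms of degree $m$ that have $2m$ simple critical points $0=\theta_0<\dots<\theta_{2m-1}$, with a maximum at $\theta_0$. They form a manifold of dimension $m$, which contains $\cos m\theta$. The critical values $v_j=g(\theta_j)$ map it to the $m$-dimensional convex set
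\[
v_{j+m}=(-1)^mv_j,\qquad (-1)^j(v_j-v_{j+1})>0 .
\]

A variation $\dot g$ in the kernel of the differential vanishes at all the $\theta_j$, so it is a multiple of $g'$. Since $\dot g'(0)=0$ and $g''(0)\ne0$, it is zero. The map is also proper: bounded critical values bound $g$, and adjacent critical points cannot merge while their values stay apart. So the map is a covering, and $g$ can be chosen as a continuous function of $(v_j)$.

\emph{Step 2: the leading form.} Take $v_j=\eps_j$ for outer $j$. For inner $j$ take $v_j=\eps_jt_j$, where $t_j=t_{j+m}\in[0,t^*]$ and $t^*<1$. The outer critical points are regular, with sign $\eps_j$.

At an inner point, $\eps_jg$ has a nondegenerate minimum. If $t_j=0$, then $\eps_ja(0,\theta_j)<0$. If $t_j=t^*$, then $\eps_jg$ rises by only $1-t^*$ from $\theta_j$ to the neighboring maxima. Since $|g|\le1$, Bernstein's inequality gives $|g'''|\le m^3$. It follows that $g''(\theta_j)=O((1-t^*)^{1/3})$, uniformly in the other parameters. So $\eps_ja(0,\theta_j)>0$ at $t_j=t^*$, provided that $t^*$ is close to $1$.

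All the elements of $A$ are inner. For inner $j\notin A$, $0\le j<m$, take $t_j=t^*$ if $\sigma_j=\eps_j$, and $t_j=0$ otherwise. By the Poincar\'e--Miranda theorem, the remaining $t_j$ can be chosen so that $a(0,\theta_j)=0$ for all $j\in A$. These points and their antipodes are neutral. Every other $\theta_j$ is regular, with sign $\sigma_j$.

\emph{Step 3: the neutral points.} Put $W=\prod_{j\in A}\sin(\theta-\theta_j)$. A form $L$ of degree at least $|A|-1$ can take arbitrary values at the $\theta_j$, $j\in A$. Adding $W^2L$ to $g$, with $\deg L=m-2|A|$, keeps these points critical and changes $a(0,\theta_j)$ by $-2W'(\theta_j)^2L(\theta_j)$. So the $|A|$ equations $a(0,\theta_j)=0$ are independent. Near $g$ they define a submanifold of codimension $|A|$ in the space of forms.

Now let $f=r^mg+r^{m+1}g_1+O(r^{m+2})$. On the curve $\{b=0\}$ through a neutral point $\theta_j$ we have $a=\chi_jr+O(r^2)$, where $\chi_j$ depends continuously on $(g,g_1)$. For $g_1=W^2L$, with $\deg L=m+1-2|A|$,
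\[
\chi_j=-2W'(\theta_j)^2L(\theta_j),\qquad \chi_{j+m}=(-1)^{m+1}\chi_j .
\]
Choose $L$ so that $\chi_j$ has the sign $\sigma_j$ for $j\in A$. Then $\chi_{j+m}$ has the sign $\sigma_{j+m}$. These conditions are open. They give $|a|+|b|\ge cr$, so $f$ is of finite type, and Proposition \ref{prop:read} applies.
\end{proof}

\begin{proposition}\label{prop:real}
The word with $2h$ thin letters, $h\ge3$, is realized by a submanifold of codimension $c_h$. Every word with $2h$ letters, not all thin, is realized by a submanifold of codimension at most $24h^2$.
\end{proposition}

\begin{proof}
For the first assertion, take $m=h$ and $\sigma_j=\eps_j=(-1)^j$ in Lemma \ref{lem:real}.

For the second, form $(\sigma_j)$ by writing each thin letter once and each thick letter three times. The strings have odd lengths and alternating signs. So we can number the positions in such a way that the positive strings begin and end at even indices, and the negative ones at odd indices. Let $\eps_j$ be the sign of the last thick string that begins at or before $j$, in the cyclic order.

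Where $\eps=+$, every negative string is thin and occupies an odd index. If $\eps$ is not constant, a maximal stretch with $\eps=+$ begins and ends at even indices. The symmetric statements hold for $\eps=-$. Hence $\sigma_j=\eps_j$ at the outer indices, and no two inner indices are adjacent.

These properties, and the word, do not change when a thick string is lengthened by two. Suppose that $\eps$ has $2e\ge2$ stretches. Each has odd length and contains a thick string, so we can make the $i$-th and the $(i+e)$-th stretches equally long for every $i$. If $2m$ is the new total length, then $m\equiv e\pmod2$, so $\eps_{j+m}=(-1)^m\eps_j$. If $\eps$ is constant, we make $m$ even instead.

The initial length is at most $6h$, so this can be done with $2m\le12h$. Further lengthening increases $m$ in steps of two, and we arrange that $m=6h$ or $m=6h+1$. If $j\in A$, then $\sigma\ne\eps$ at $j$ or at $j+m$, and this happens only at thin letters. So $|A|\le2h\le m/3$. Lemma \ref{lem:real} gives codimension at most
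\[
c_{6h+1}+2h=18h^2+11h-5\le24h^2 .\qedhere
\]
\end{proof}

\subsection{Umbilic Points of Order Three}

\begin{proposition}\label{prop:three}
An umbilic of finite type and order three has $h\ge1$ and $h+T\le3$. Up to exchange of signs, the following hold.
\begin{itemize}
\item[i)] If the cubic part of $f$ is not a cube, the word is $D_1$, $D_2$, $D_3$ or $({\oplus}{-}{+}{-})$. The last one requires a neutral point, and is realized in codimension one.
\item[ii)] If the cubic part is a multiple of $y^3$ and the coefficient of $x^3y$ is not zero, the word is $({+}{-}{+}{-})$.
\item[iii)] The word $({\oplus}{-})$ is realized in codimension three.
\end{itemize}
\end{proposition}

\begin{proof}
If the cubic part is not a cube, Proposition \ref{prop:read} applies. Both signs occur, at the maximum and the minimum of $g$. If all the critical points are regular, Remark \ref{rem:sym} leaves $D_1$, $D_2$ and $D_3$. If one is neutral, then it or its antipode is a positive local minimum of $g$. The signs are then $(+,\sigma,+,-,\sigma',-)$. This gives $D_2$ or $D_3$ if $\sigma'=-\sigma$, and the last word of i) if $\sigma'=\sigma$. That case is realized by Lemma \ref{lem:real}, with $\eps=(+,+,+,-,-,-)$ and $|A|=1$.

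For a cube, we may rotate the axes and multiply $f$ by a positive constant so that $f=y^3/6+O(4)$. By Lemma \ref{lem:dir}, there is a single characteristic leaf in the direction $\pi/2$, which is positive, and a single one in the direction $-\pi/2$, which is negative. All the others are tangent to the $x$-axis. We study those with $x>0$. The reflection $x\mapsto-x$ takes care of the rest.

The set $f_{xx}=f_{yy}$ is a smooth graph $y=z(x)=O(x^2)$. Put $Y=y-z(x)$. A nearly horizontal leaf is positive where $Y<0$ and negative where $Y>0$. Let $\lambda(x)$ and $\beta(x)$ be the values of $f_{yy}$ and $f_{xy}$ on the graph. Both are $O(x^2)$, and $\beta$ has finite order by \eqref{eq:loj}. Put
\[
\kappa=\min\Big\{\operatorname{ord}\lambda,\ \frac{\operatorname{ord}\beta+1}2\Big\}\ge\frac32 .
\]
Then $\lambda'=(c+o(1))x^{\kappa-1}$ and $\beta=(d+o(1))x^{2\kappa-1}$, with $(c,d)\ne(0,0)$.

On the graph, $\lambda'=f_{xyy}+z'f_{yyy}$ and $\beta'=f_{xxy}+z'f_{xyy}$. With these identities, \eqref{eq:lc} becomes
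\begin{equation}\label{eq:exact}
(1-z'^2)\beta+(\lambda'-z'\beta')Y+O(Y^2)=(f_{xx}-f_{yy}+2z'f_{xy})Y'+f_{xy}Y'^2 .
\end{equation}
Here $f_{xx}-f_{yy}=-Y(1+o(1))$, $f_{xy}=\beta+o(Y)$ and $z'\beta'=O(\beta)$. Along a characteristic leaf $Y'\to0$, so
\begin{equation}\label{eq:Y}
(1+o(1))\beta+\lambda'Y+(1+o(1))YY'+O(Y^2)=0 .
\end{equation}
In particular $Y\neq0$ for small $x$. With $Y=x^\kappa\eta$ and $q=x\eta'$, this reads
\begin{equation}\label{eq:eta}
(1+o(1))\,\eta q=-P(\eta)+o(1+\eta^2),\qquad P(\eta)=\kappa\eta^2+c\eta+d .
\end{equation}

For small $x$, the function $\eta$ can cross a level where $\eta P(\eta)\ne0$ in one direction only. So it has a limit $\eta_0$. If $\eta_0$ were infinite, \eqref{eq:eta} would give $xY'/Y\to0$, contrary to $Y=o(x)$. So $\eta_0$ is finite. Then $q\to0$ along some sequence $x\to0$, and $P(\eta_0)=0$.

If $\eta_0\ne0$, then $q\to0$ by \eqref{eq:eta}. Divided by $x^{2\kappa-1}$, equation \eqref{eq:exact} is smooth in $(\sqrt x,\eta,q)$, and it reduces to $P(\eta)+\eta q=0$ at $x=0$. Solving for $q$ near a nonzero root $\eta_0$ gives a smooth vector field in $(\sqrt x,\eta)$. It is singular at $(0,\eta_0)$, with eigenvalues $\frac12$ and $-P'(\eta_0)/\eta_0$. So a simple nonzero root carries at least one leaf, and exactly one if $P'(\eta_0)/\eta_0>0$. There are three cases.

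If $d>0$, the real roots of $P$ have the same sign, and hence so do the leaves.

If $d<0$, there are exactly two leaves, a positive one below a negative one.

If $d=0$, the root $-c/\kappa$ carries exactly one leaf, whose sign is that of $c$. For a leaf with $\eta_0=0$, evaluate \eqref{eq:Y} along a sequence on which $q\to0$. This shows that $Y$ has the sign of $-c\beta$, so all such leaves have the same sign. Their eigenvalue $f_{xx}+y'f_{xy}=\lambda+o(x^\kappa)$ has the sign of $c$. If the sign of these leaves is opposite to that of $c$, then by Lemma \ref{lem:sign} they cannot fill a fan, so there is at most one.

In every case, either the leaves tangent to a half of the $x$-axis all have the same sign, or they are a single positive leaf below a single negative one. Start from the word $({+}{-})$ of the two vertical leaves. Each half-axis then does one of three things: nothing, making one of these two letters thick, or inserting two thin letters. Hence $h+T\le3$.

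In ii), $\kappa=3/2$ and $c=0$, and $d$ has opposite signs for the two half-axes. One half-axis inserts two letters and the other carries no leaf.

For iii), take $f=y^3/6+x^4/12+x^4y/16$. On both half-axes $P=2\eta^2+2\eta+\frac14$, which has two simple negative roots. So the word is $({\oplus}{-})$. The same holds for all nearby $5$-jets whose cubic part is a cube and which, after the rotation above, have no term $x^3y$. These are three independent conditions.
\end{proof}

\section{A Summarizing Theorem for $n$ Parameters}\label{sec:5}

Fix an oriented surface $\mathbb M$ and a manifold $\mathbb L$ of dimension $n$. An \emph{$n$-parameter family} is a smooth map $\alpha:\mathbb M\times\mathbb L\to\R^3$ such that each $\alpha_\tau=\alpha(\cdot,\tau)$ is an immersion. As in \cite{cod2}, the space of families has the Whitney topology, and \emph{generic} refers to a residual subset.

A pattern \emph{occurs stably} with $n$ parameters if every family in some nonempty open set has an umbilic with that pattern. The least such $n$ is the \emph{codimension} of the pattern, written $\cod$. Put
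\[
h_n=\max\{m:\ c_m\le n\}=\Big\lfloor\frac{\sqrt{8n+49}-1}2\Big\rfloor .
\]

\begin{theorem}\label{th:2}
\begin{itemize}
\item[a)] For a generic $n$-parameter family, the pairs $(p,\tau)$ such that $p$ is an umbilic of $\alpha_\tau$ form a submanifold of dimension $n$. Each of these umbilics is of finite type, and its pattern is $O$ or a word with $h\le h_n$. A word with $h=h_n$ occurs stably.
\item[b)] Every word $\mathbf w$ occurs stably. If it has $2h$ letters, then
\[
\frac{h(h+1)}2-6\ \le\ \cod\mathbf w\ \le\ 24h^2 .
\]
The lower bound is attained when $h\ge3$ and all the letters are thin. The number of words of codimension at most $n$ lies between $2^{c\sqrt n}$ and $2^{C\sqrt n}$, for positive constants $c,C$ and all $n\geq1$.
\item[c)] Up to exchange of signs, Table \ref{tab} lists exactly the patterns of codimension at most five. For $n\le5$, a generic $n$-parameter family displays only those of codimension at most $n$.
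\end{itemize}
\end{theorem}

\begin{proof}
The umbilic $l$-jets of immersions form a submanifold of codimension two of the jet space. By Subsection \ref{ssec:hess}, a local choice of tangent frame defines a submersion from it to $\mathcal J^l$. By Thom's Transversality Theorem, the umbilics of a generic family form a submanifold of dimension $n$, and their jets avoid any given rotation invariant semialgebraic subset of $\mathcal J^l$ of codimension greater than $n$.

\emph{Step 1: finite type.} We follow a method of Tougeron \cite{to}. Let $\mathcal E$ be the ring of smooth germs at $0$, with maximal ideal $\mathfrak m$, and put $I_f=(f_{xx}-f_{yy},f_{xy})$. Let $V_l\subset\mathcal J^l$ be the algebraic set on which
\[
\dim\mathcal E/(I_f+\mathfrak m^{l-1})\ge l-1 .
\]
If the $l$-jet of $f$ is not in $V_l$, Nakayama's lemma gives $\mathfrak m^{l-2}\subset I_f$. Then $f$ is of finite type, and its higher jets are not in the sets $V_{l'}$, $l'>l$.

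Let $\tilde f$ be any polynomial in $\mathcal J^l$, and put $f=\tilde f+\operatorname{Re}(x+iy)^{l+1}$. The forms of top degree of the two generators of $I_f$ have no common complex factor. So $I_f$ has finite codimension, and the jet of $f$ is outside $V_{l'}$ for large $l'$. Apply this to one point in each irreducible component of $V_l$. It follows that $V_{l'}$ has greater codimension than $V_l$ when $l'$ is large. Hence some $V_l$ has codimension greater than $n$, and generic families avoid it.

Generic families also avoid the jets of order greater than $h_n$. Theorem \ref{th:1} now gives the first two sentences of a). Since generic families are dense, it gives the lower bound in b) as well.

\emph{Step 2: stable occurrence.} Suppose that a submanifold $\Sigma\subset\mathcal J^l$ of codimension $n$ realizes a pattern. We claim that the pattern occurs stably with $n$ or more parameters.

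Take an immersion with an umbilic whose jet is in $\Sigma$. Near that point, perturb it by all small polynomial maps of degree at most $l$, and let $\mathbb P$ be the space of these perturbations. The pairs in $\mathbb M\times\mathbb P$ that give an umbilic with jet in $\Sigma$ form, locally, a submanifold $\mathbb X$ of codimension $n+2$. These umbilics are isolated, so the projection $\mathbb X\to\mathbb P$ has discrete fibers. By the rank theorem, it is an immersion at some point.

Choose an $n$-disc in $\mathbb P$ transversal to the image at that point. This gives a local $n$-parameter family whose jet extension meets the condition $\Sigma$ transversally. Cut-off functions extend it to $\mathbb M\times\mathbb L$. The transversal intersection persists under perturbation, and when parameters are added. This proves the claim.

Proposition \ref{prop:real} now gives the upper bounds in b), except for the thin words with $h=1$ and $h=2$. The first is $D_1$, of codimension zero \cite{da,gs}. The second is realized in codimension two by Proposition \ref{prop:three} ii). The thin word with $h=h_n$ completes a). The number of words with $2h$ letters lies between $4^h/(2h)$ and $4^h$, which gives the count in b).

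\emph{Step 3: at most five parameters.} The following conditions on jets have the codimensions shown.
\begin{center}
\begin{tabular}{ll}
order three, with a critical point that is not regular & $\ge1$\\
the cubic part is a cube & $2$\\
the cubic part is a cube and the term $x^3y$ is absent & $3$\\
order at least four & $4$\\
order four, with a critical point that is not regular & $\ge5$\\
order four, with a triple linear factor in the quartic part & $6$\\
order at least five & $9$
\end{tabular}
\end{center}
In the third line the axes are chosen as in Proposition \ref{prop:three}. In the first and fifth lines, the resultant of $f_{xx}-f_{yy}$ and $f_{xy}$ vanishes for the leading form, which is not the case for $\operatorname{Re}(x+iy)^m$.

Up to exchange of signs there are six words with $h+T\le3$. By Proposition \ref{prop:three} and Step 2, they have the codimensions given in the first four rows of Table \ref{tab}, and no other pattern has order three.

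It remains to consider order four, without a triple linear factor. By Proposition \ref{prop:read}, the only possible new patterns are $O$ and the words with $h+T=4$:
\[
({\oplus}{-}{\oplus}{-}),\qquad({+}{-}{+}{-}{+}{-}{+}{-}),\qquad({\oplus}{-}{+}{-}{+}{-}),\qquad({\oplus}{\ominus}{+}{-}).
\]
By Remark \ref{rem:sym}, the third word requires a neutral point, and hence five parameters.

The fourth word does not occur in this case. It would use all eight zeros of $g'$, counted with multiplicity. Number them $0,\dots,7$, starting with the letter $\oplus$. By Proposition \ref{prop:read}, $g>0$ at the zeros $0,1,2$, and $g<0$ at the zeros $3,4,5$. But the zeros $0$ and $4$ are antipodal, and $g(\theta+\pi)=g(\theta)$.

Finally, apply Lemma \ref{lem:real} with $m=4$ and all $\eps_j=+$. For $(\sigma_1,\sigma_3,\sigma_5,\sigma_7)$ take
\[
(+,+,+,+),\qquad(+,-,+,-),\qquad(-,-,-,-),\qquad(+,-,-,-).
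\]
The first three choices have $A=\emptyset$, and realize $O$ and the first two words in codimension four. The last has $|A|=1$, and realizes the third word in codimension five. This proves c).
\end{proof}

\begin{remark}
Theorem \ref{th:1} is false for general isolated umbilics of smooth surfaces, since the flat examples of \cite{au} have index greater than one. Within finite type, two questions are not settled here. One is the exact codimension of a general word, which Theorem \ref{th:2} gives only up to a constant factor. The other is the return map $\Pi$ of the pattern $O$, that is, the center--focus problem for the foliation that turns around the umbilic.
\end{remark}

\begin{thebibliography}{99}

\bibitem{an} N. Ando, \emph{An isolated umbilical point of the graph of a homogeneous polynomial}, Geom. Dedicata \textbf{82} (2000), 115--137.

\bibitem{afu} N. Ando, T. Fujiyama and M. Umehara, \emph{$C^1$-umbilics with arbitrarily high indices}, Pacific J. Math. \textbf{288} (2017), 1--26.

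\bibitem{au} N. Ando and M. Umehara, \emph{A simple construction of smooth counterexamples to the Loewner and Carath\'eodory conjectures}, arXiv:2610.34036.

\bibitem{bcr} J. Bochnak, M. Coste and M.-F. Roy, \emph{Real Algebraic Geometry}, Springer, 1998.

\bibitem{bo} G. Bol, \emph{\"Uber Nabelpunkte auf einer Eifl\"ache}, Math. Z. \textbf{49} (1943/44), 389--410.

\bibitem{da} G. Darboux, \emph{Le\c{c}ons sur la th\'eorie g\'en\'erale des surfaces}, vol. IV, Note VII, Gauthier-Villars, 1896.

\bibitem{dav} C. Davis, \emph{Extrema of a polynomial}, Amer. Math. Monthly \textbf{64} (1957), 679--680.

\bibitem{dla} F. Dumortier, J. Llibre and J. C. Art\'es, \emph{Qualitative Theory of Planar Differential Systems}, Springer, 2006.

\bibitem{ft} M. A. C. Fernandes and F. Tari, \emph{On the multiplicity of umbilic points}, arXiv:2106.10998.

\bibitem{cod2} R. Garcia and J. Sotomayor, \emph{Codimension two umbilic points on surfaces immersed in $\R^3$}, arXiv:math/0601246.

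\bibitem{gu} J. Guckenheimer, \emph{Degenerate umbilic points of analytic surfaces}, arXiv:2402.17060.

\bibitem{gms} C. Gutierrez, F. Mercuri and F. S\'anchez-Bringas, \emph{On a conjecture of Carath\'eodory: analyticity versus smoothness}, Experiment. Math. \textbf{5} (1996), 33--37.

\bibitem{gs} C. Gutierrez and J. Sotomayor, \emph{Structurally stable configurations of lines of principal curvature}, Ast\'erisque \textbf{98--99} (1982), 195--215.

\bibitem{ggs} C. Gutierrez, J. Sotomayor and R. Garcia, \emph{Bifurcations of umbilic points and related principal cycles}, J. Dynam. Differential Equations \textbf{16} (2004), 321--346.

\bibitem{ha} H. Hamburger, \emph{Beweis einer Carath\'eodoryschen Vermutung}, I, Ann. of Math. \textbf{41} (1940), 63--86; II and III, Acta Math. \textbf{73} (1941), 175--332.

\bibitem{iv} V. V. Ivanov, \emph{The analytic Carath\'eodory conjecture}, Siberian Math. J. \textbf{43} (2002), 251--322.

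\bibitem{kl} T. Klotz, \emph{On G. Bol's proof of Carath\'eodory's conjecture}, Comm. Pure Appl. Math. \textbf{12} (1959), 277--311.

\bibitem{la} L. Lazarovici, \emph{Elliptic sectors in surface theory and the Carath\'eodory--Loewner conjectures}, J. Differential Geom. \textbf{55} (2000), 453--473.

\bibitem{sm} B. Smyth, \emph{The nature of elliptic sectors in the principal foliations of surface theory}, EQUADIFF 2003, World Scientific, 2005.

\bibitem{to} J.-C. Tougeron, \emph{Id\'eaux de fonctions diff\'erentiables}, Springer, 1972.

\end{thebibliography}

\end{document}
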